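# The singularity theorems of Penrose and Hawking for metrics of class $W^{1,p}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Penrose's singularity theorem for continuous Lorentzian metrics in $W^{1,p}_{\rm loc}$ with $p>n-1$, where $n$ is the dimension of spacetime. We prove the globally hyperbolic Hawking theorem for $p>n$. The energy conditions are assumed only in the sense of distributions. No curvature bound, non-branching condition or causal plainness is assumed. The Penrose theorem is new even for Lipschitz metrics.

## 1. Introduction

Nigsch [N] regularizes distributional tensor fields so that nonlinear operations can be applied to them. A main purpose of this line of work (see [NV]) is to make the curvature of non-smooth spacetimes usable in general relativity. A basic test, going back to Hawking and Ellis [HE, §8.4], is whether an energy condition on the distributional Ricci tensor still forces singularities. The best previous results are the following.

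* **Penrose's theorem** was proved for $C^1$ metrics by Graf [G]. The Lipschitz case was left open in [CGHKS]. Cavalletti, Manini and Mondino have a version for continuous metrics (see [CMM]). It assumes a synthetic optimal-transport energy condition in place of the distributional one, and takes the affine parameter as part of the data.
* **Hawking's theorem** was proved for Lipschitz metrics by Calisti, Graf, Hafemann, Kunzinger and Steinbauer [CGHKS]. Kunzinger, Reintjes, Steinbauer and Vega-González [KRSV] proved it for $g\in W^{1,p}$, $p>2n$, assuming also $\mathrm{Riem}\in L^p$. Such metrics are $C^1$ in suitable coordinates. They note that without this curvature bound it is unclear even how to define a geodesic.

We prove Penrose's theorem for $p>n-1$ and Hawking's for $p>n$, with no assumption on curvature besides the energy condition.

By Sobolev embedding, the first range contains every metric with $(g,\partial_tg)\in C^0_t(H^s_{\rm loc}\times H^{s-1}_{\rm loc})$ and $s>(n-1)/2$. This is the whole scaling-subcritical range of the Einstein equations. For $n=4$ the second range contains $s>7/4$. Both theorems therefore cover the $H^2$ regularity of [KRS].

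The proof combines a segment inequality, in the spirit of [CC] and [GKOS] but weighted by the Jacobian, with the integral comparison estimate of Petersen and Wei [PW]. Together these give focusing, and they also let us pass to the limit in the geodesic equation. In particular they produce affine parameters. The same argument supplies the push-up property needed in Penrose's proof, which can fail for general non-Lipschitz metrics [CG].

We do not reach the Geroch–Traschen exponent $p=2$ [GT], and we treat only globally hyperbolic spacetimes.

## 2. Definitions and results

Let $M$ be a connected smooth $n$-manifold with a complete background Riemannian metric $h$, whose norm is written $|\cdot|$. Let $g\in C^0\cap W^{1,p}_{\rm loc}$, $2<p<\infty$, be a time-oriented metric of signature $(-,+,\dots,+)$. Fix a Borel representative of the tensor $\Gamma=\nabla^g-\nabla^h\in L^p_{\rm loc}$.

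Causal curves are locally Lipschitz. The relation $\ll$ and the open sets $I^\pm$ are defined by piecewise $C^1$ timelike curves. *Globally hyperbolic* means that there is a Cauchy hypersurface [S].

**Energy conditions.** In a chart, $\mathrm{Ric}=P(g)\partial^2g+Q(g)(\partial g,\partial g)$ with $P,Q$ smooth. For $\phi\in C^0\cap W^{1,2}$ and $v\in L^2$ put $\phi\,\partial v=\partial(\phi v)-v\,\partial\phi$. This defines the distribution $\mathrm{Ric}(X,X)$ for local vector fields $X\in C^0\cap W^{1,p}$, continuously in $X$.

The *strong energy condition* (SEC) is $\mathrm{Ric}(X,X)\ge0$ for all such timelike $X$. The *null energy condition* (NEC) is the same for null $X$. By approximating $X$, these follow from the conditions used in [CGHKS] and [G].

**Geodesics.** A *geodesic* is a $W^{2,1}_{\rm loc}$ curve with $\gamma'\ne0$ and
$$\nabla^h_{\gamma'}\gamma'+\Gamma(\gamma)(\gamma',\gamma')=0\quad\text{a.e.}$$
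Since $\Gamma$ is determined only almost everywhere, we discard exceptional curves, following Fuglede [Fu].

A *weight* is a Borel function $G:M\to[0,\infty]$ in $L^p_{\rm loc}$. A curve on a bounded interval is *$G$-integrable* if $\int G(\gamma(s))\,ds<\infty$. A family of curves is *negligible* if, for some weight $G$, none of its members is $G$-integrable.

Countable unions of negligible families are negligible. Taking $G=\infty$ on a null set shows that a change of representative of $\Gamma$ affects only a negligible family.

We call $(M,g)$ *timelike (null) complete* if the following holds. For every compact set $\mathcal K$ of timelike (null) vectors and every $L<\infty$, there is a compact $\mathcal K'\subset TM$ such that the geodesics
$$\gamma:[0,l]\to M,\qquad l\le L,\quad \gamma'(0)\in\mathcal K,\quad \gamma'([0,l])\not\subset\mathcal K'$$
form a negligible family. For smooth metrics this is the usual notion, by continuous dependence on initial data and Fubini's theorem.

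A *blow-up* is a future or past directed causal geodesic $\gamma:[0,l)\to M$ with $l<\infty$, relatively compact image, and $|\gamma'(s)|\to\infty$ as $s\to l$. It is an incomplete geodesic with infinite blueshift. In a timelike (null) complete spacetime, the timelike (null) blow-ups are negligible: exhaust $\mathcal K$ and $L$ countably.

**Initial conditions.** Mean curvature is also defined only almost everywhere, so we thicken the initial surface, as in [CGHKS].

Let $S$ be a $k$-manifold without boundary. A *thickened surface* is a $C^1$ diffeomorphism $\Psi\in W^{2,p}_{\rm loc}$ from a neighbourhood of $S\times\{0\}$ in $S\times\mathbb R^{n-k}$ onto an open subset of $M$, whose slices are spacelike. Put $S_0=\Psi(S\times\{0\})$. The expansion of a slice in a normal direction $\nu$ is $\theta(\nu)=-\sum_i g(\nabla_{e_i}e_i,\nu)$, where $(e_i)$ is an orthonormal tangent frame. Let $\beta>0$.

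* $\Psi$ is *$\beta$-contracting* if $k=n-1$ and $\theta(\nu)\le-\beta$ a.e. for the future unit normal. We call the transverse coordinate $b$.
* $\Psi$ is *$\beta$-trapped* if $k=n-2$, $S$ is compact, and, with transverse coordinates $(a,b)$, the vector $\partial_a\Psi$ is future timelike and $\theta(\nu)\le-\beta$ a.e. for both future null normals. These are normalized by $g(\nu,\partial_a\Psi)=-1$.

For $g\in C^1$, every classical closed trapped surface yields such a $\Psi$ for some $\beta>0$. If its normal bundle is nontrivial, use a nearby double cover.

**Theorem A (Penrose).** *Let $n\ge3$ and $p>n-1$. Suppose $(M,g)$ has a noncompact Cauchy hypersurface, satisfies the NEC, and contains a $\beta$-trapped $\Psi$. Then it is null incomplete. More precisely, at least one of the following holds.*

1. *The null blow-ups are not negligible.*
2. *For every compact $K_0\subset M$ and every small $\delta>0$, there is a non-negligible family of geodesics that start with a normalized null normal of a slice $\Psi(S\times\{(a,0)\})$, $|a|\le\delta$, and leave $K_0$ within affine time $(n-2)/\beta$.*

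**Theorem B (Hawking).** *Let $p>n\ge2$. Suppose $(M,g)$ is globally hyperbolic, satisfies the SEC, and contains a $\beta$-contracting $\Psi$. Assume that $S_0\cap J^-(y)$ is compact for every $y$, as holds when $S_0$ is compact or Cauchy. Then at least one of the following holds.*

1. *The timelike blow-ups are not negligible.*
2. *Every piecewise $C^1$ future timelike curve starting on $S_0$ has length at most $(n-1)/\beta$.*

*If $S$ is compact, $(M,g)$ is timelike incomplete in either case.*

We do not know whether alternative 1 can occur under these hypotheses. A condition on the time derivative of $g$ alone excludes it.

**Proposition C.** *Let $(M,g)$ be globally hyperbolic. Suppose each point has a chart, with $\partial_0$ and $dx^0$ timelike, in which*
$$|\partial_0g|\le\mu(x^0)+\pi(x)\quad\text{a.e.},$$
*where $\mu,\pi\ge0$, $\mu\in L^1$, and $e^{\kappa\pi}\in L^1$ for some $\kappa>0$. Then blow-ups are negligible.*

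Thus alternative 2 holds for stationary metrics, for $\partial g\in L^1_tL^\infty_x$, and for $\partial g\in\mathrm{BMO}_{\rm loc}$. For Lipschitz metrics we obtain a conclusion in the classical form.

**Corollary D.** *If $g$ in Theorem A is locally Lipschitz, there is a future inextendible null geodesic in the sense of Filippov that starts with a normalized normal of $S_0$ and has affine length at most $(n-2)/\beta$.*

**Example.** For $\frac12<\alpha<1$ consider
$$g=-dt^2+(1-t)^2\big[(1+|y|^\alpha)^{-4/\alpha}|dy|^2+dz^2\big]$$
on $(-\infty,1)\times S^2\times S^1$, where $y$ is a stereographic coordinate. This metric satisfies the SEC and lies in $W^{1,p}_{\rm loc}$ for some $p>4$. It is not Lipschitz, and its curvature is not in $L^2_{\rm loc}$. Theorem B and Proposition C apply to $\{t=0\}$ for every $\beta<3$ and give the exact lifespan $1$.

From now on $k=n-1$ in the timelike case and $k=n-2$ in the null case. In both cases
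$$p>k+1.$$

## 3. Regularization

The following lemma extends the Friedrichs-type estimate of [CGHKS] to finite $p$.

**Lemma 1.** *Let $g$ be globally hyperbolic and satisfy the SEC (NEC). There are smooth Lorentzian metrics $g_j$ such that:*

1. *$g_j\to g$ locally uniformly and in $W^{1,p}_{\rm loc}$.*
2. *The cones of all $g_j$ and of $g$ lie inside those of one smooth globally hyperbolic metric $\hat g$.*
3. *$\mathrm{Ric}[g_j](v,v)\ge-f_j|v|^2$ for all $g_j$-timelike ($g_j$-null) $v$, where $f_j\ge0$ is continuous and $f_j\to0$ in $L^{p/2}_{\rm loc}$.*

*Proof.* All norms are local.

*One chart.* Let $g_\varepsilon=g*\rho_\varepsilon$, with a mollifier $\rho\ge0$. Then
$$\|g_\varepsilon-g\|_p=O(\varepsilon),\qquad \varepsilon\|\partial^2g_\varepsilon\|_p\to0.\tag{1}$$
The second statement holds because $\partial\rho$ has mean zero.

Apply Gram–Schmidt to a smooth frame whose first vector is timelike. This gives an orthonormal frame $E_i(x,g)$ depending smoothly on $x$ and on the value of the metric. Put
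$$R_{il}[g]=\mathrm{Ric}[g](E_i,E_l)=P_{il}(x,g)\partial^2g+Q_{il}(x,g)(\partial g,\partial g).$$
We claim that
$$R_{il}[g_\varepsilon]-R_{il}[g]*\rho_\varepsilon\to0\quad\text{in }L^{p/2}.\tag{2}$$
This is clear for the quadratic terms. Each remaining term has the form
$$\begin{aligned}T_\varepsilon v&=\phi_\varepsilon\,\partial(v*\rho_\varepsilon)-(\phi\,\partial v)*\rho_\varepsilon\\
&=\int\big(\phi_\varepsilon(x)-\phi(x-y)\big)v(x-y)\,\partial\rho_\varepsilon(y)\,dy+(v\,\partial\phi)*\rho_\varepsilon .\end{aligned}$$
Here $v$ is a component of $\partial g$, and $\phi$, $\phi_\varepsilon$ are corresponding components of $P_{il}(x,g)$, $P_{il}(x,g_\varepsilon)$.

For $|y|\le\varepsilon$ we have $\|\phi_\varepsilon-\phi(\cdot-y)\|_p\le C\varepsilon$. Hence $\|T_\varepsilon v\|_{p/2}\le C\|v\|_p$ for every $v\in L^p$. For smooth $v$, the first expression for $T_\varepsilon v$ tends to zero uniformly. Density proves (2).

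For constant Minkowski-timelike (null) $\xi$, the energy condition gives $\xi^i\xi^lR_{il}[g]*\rho_\varepsilon\ge0$. Every $g_\varepsilon$-timelike (null) vector equals $\xi^iE_i(x,g_\varepsilon)$ for such a $\xi$. So (2) gives assertion 3 for $g_\varepsilon$.

*Patching.* Take a locally finite partition of unity $\chi_\alpha$ and chartwise mollifications $g_{\alpha,\varepsilon}$. Put $\tilde g=\sum\chi_\alpha g_{\alpha,\varepsilon}$ and $d_\alpha=g_{\alpha,\varepsilon}-\tilde g$. Then $d_\alpha\to0$ in $C^0\cap W^{1,p}$, and by (1)
$$|d_\alpha|\,\big(|\partial^2g_{\alpha,\varepsilon}|+|\partial g_{\alpha,\varepsilon}|^2\big)\to0\quad\text{in }L^{p/2}.\tag{3}$$
Since $\sum\chi_\alpha=1$,
$$\partial^2\tilde g=\sum\big(\chi_\alpha\partial^2g_{\alpha,\varepsilon}+2\,\partial\chi_\alpha\,\partial d_\alpha+d_\alpha\,\partial^2\chi_\alpha\big).$$
Therefore $\mathrm{Ric}[\tilde g]-\sum\chi_\alpha\mathrm{Ric}[g_{\alpha,\varepsilon}]\to0$ in $L^{p/2}$.

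Using the frames $E_i$, each $\tilde g$-timelike (null) vector $v$ lies within $C|d_\alpha||v|$ of a $g_{\alpha,\varepsilon}$-timelike (null) vector. By (3), assertion 3 holds for $\tilde g$.

Finally, a continuous globally hyperbolic metric admits a smooth globally hyperbolic $\hat g$ with strictly wider cones [S, §4]. Define $g_j$ like $\tilde g$, using the scale $\min(1/j,\varepsilon_\alpha)$ in chart $\alpha$. For small enough $\varepsilon_\alpha$ assertion 2 holds. On each compact set the scale is eventually $1/j$, so assertions 1 and 3 hold too. ∎

A subscript $j$ refers to $g_j$, which is globally hyperbolic by assertion 2. Passing to a subsequence, we may assume that
$$G_*=\sum_j2^j\big(|\Gamma_j-\Gamma|+f_j^{1/2}\big)\in L^p_{\rm loc}.$$
Later subsequences keep their indices. We use two elementary facts.

**(O)** If $x\ll y$, there are neighbourhoods $U\ni x$ and $W\ni y$ such that $x'\ll_jy'$ on $U\times W$ for all large $j$. If the connecting curve has length greater than $L'$, we can also arrange that the time separation satisfies $\tau_j>L'$ on $U\times W$. This follows by perturbing the curve in $C^1$.

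**(K)** All $g_j$-causal curves with endpoints in a given compact set lie in one compact set $K$ and have $h$-length at most $L_K$, independently of $j$. This follows from global hyperbolicity of $\hat g$, and holds for $g$-causal curves too.

Approximate $\Psi$, on a given compact part of its domain, by smooth embeddings $\Psi_j$ in $C^1\cap W^{2,p}$. Then $\Gamma_j\circ\Psi_j\to\Gamma\circ\Psi$ in $L^p$, as one sees by comparing $\Gamma$ with continuous tensors. So the expansions converge in $L^p$. By Fubini's theorem there are $b_j\to0$ such that
$$\eta_j:=(\theta_j+\beta)_+\to0\quad\text{in }L^p(\{b=b_j\}).\tag{4}$$

## 4. Congruences of the smooth metrics

We use three types of congruence for $g_j$. Each consists of the geodesics $\gamma_z$ whose initial velocity $z$ lies in an $(n-1)$-manifold $Z$.

**Type I.** Let $\Sigma=\Psi_j(S'\times\{b_j\})$, where $\Psi$ is $\beta$-contracting and $S'\subset S$ is a compact smooth domain. Let $Z$ consist of the future unit normals over the interior of $\Sigma$. Put
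$$\Omega=I_j^+(\Sigma)\setminus J_j^+(\partial\Sigma),\qquad u=\tau_j(\Sigma,\cdot),\qquad \ell(z)=\sup\{s:u(\gamma_z(s))=s\}.$$

**Type II.** Let $\Sigma^a=\Psi_j(S\times\{(a,b_j)\})$ for $|a|\le\delta$, where $\Psi$ is $\beta$-trapped. Let $Z$ consist of the normalized future null normals for $|a|<\delta$. Put
$$\Omega=I_j^+(\Sigma^{-\delta})\setminus J_j^+(\Sigma^\delta),\qquad u(y)=\max\{a:y\in J_j^+(\Sigma^a)\}.$$
For $z$ normal to $\Sigma^a$, let $\ell(z)$ be the supremum of those $s$ for which $\gamma_z((0,s])$ misses $\Sigma^a\cup I_j^+(\Sigma^a)$.

**Type III.** This is type II with $\Sigma^a=\{\zeta(a)\}$, where $\zeta$ is a fixed smooth future timelike curve. Here $Z$ consists of the null vectors along $\zeta$ with $g_j(z,\zeta')=-1$.

An empty supremum is $0$. In each case put
$$D=\{(z,s):0<s<\ell(z)\},\qquad e(z,s)=\gamma_z(s),\qquad V=e_*\partial_s.$$
A *box* is a coordinate box $B$, relatively compact in its chart, such that $\partial_0$ is future $g$-timelike on $\bar B$.

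**Lemma 2.** *The map $e$ is injective and nonsingular on $D$, and $e(D)$ contains almost all of $\Omega$. Write $e^*d\mathrm{vol}_j=A(z,s)\,dq(z)\,ds$, with $q$ a smooth positive density on $Z$. Then $\theta=\partial_s\log A$ satisfies*
$$\theta'+\theta^2/k\le f_j|V|^2.\tag{5}$$
*In types I and II one can arrange $A(z,0)=1$, and $\theta(z,0)\le-\beta+\eta_j(z)$. If a fixed box $B$ lies in $\Omega$, then for large $j$*
$$\int_B|V|\,d\mathrm{vol}_j\le C_B\operatorname{osc}_Bu.\tag{6}$$

*Proof.* We use standard smooth causality and focal point theory [O, Ch. 10 and 14].

In type I, each $y\in\Omega$ is reached by a maximizing normal geodesic. Maximization fails beyond a focal point or a corner. This gives nonsingularity and injectivity on $D$.

In types II and III we have $J_j^+(\Sigma^{a'})\subset I_j^+(\Sigma^a)$ for $a<a'$. A point $y\in\Omega$ with $u(y)=a$ lies in $J_j^+(\Sigma^a)\setminus I_j^+(\Sigma^a)$, and $|a|<\delta$. If $y\notin\Sigma^a$, take a causal curve from $\Sigma^a$ to $y$ and start it at its last point on $\Sigma^a$. It is a normal null geodesic, so $y=e(z,s)$ with $s\le\ell(z)$.

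A null geodesic enters $I_j^+(\Sigma^a)$ beyond a focal point, so $e$ is nonsingular on $D$. Two geodesics meeting at parameters in $D$ have the same $a$. They cannot meet at a corner, and by the definition of $\ell$ neither starts on the other unless they coincide. This proves injectivity.

In every type the graph of the Borel function $\ell$ is a null set. Hence $e(D)$ covers almost all of $\Omega$.

By the Gauss lemma, the pullback of $-g_j(V,\cdot)$ under $e$ is $ds$ in type I and $da$ in the other types. Thus $A$ is the area element of the $k$-dimensional cross-sections, up to a factor independent of $s$. So $\theta$ is the expansion, and (5) follows from Raychaudhuri's equation.

For (6), cover $D$ by countably many open sets on which $e$ is a diffeomorphism. On the image of each piece of $D$, the function $u$ agrees with a smooth function whose differential is $-g_j(V,\cdot)$. Also $u$ is nondecreasing on $x^0$-lines. Hence, almost everywhere in $B$,
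$$\partial_0u=-g_j(V,\partial_0)\ge c|V|.$$
Integrate along these lines. ∎

The next lemma is the one-dimensional core of the Petersen–Wei estimate [PW].

**Lemma 3.** *Let $A>0$ be smooth on $[0,T]$. Suppose $\theta=A'/A$ satisfies $\theta'+\theta^2/k\le F$ with $F\ge0$, and put $\mathcal E=\int_0^TF^{p/2}A$. For $0<r\le T$, with $C=C(k,p)$,*
$$A(T)^{1/p}\le(T/r)^{k/p}A(r)^{1/p}+CT^{1-1/p}\mathcal E^{1/p},\tag{7}$$
$$A(T)^{1/p}\le A(r)^{1/p}+CT^{1-1/p}\big(\mathcal E+\theta(0)_+^{p-1}A(0)\big)^{1/p}.\tag{8}$$

*Proof.* Take $\bar A=(r/T)^k$ for (7) and $\bar A=1$ for (8). Then $\bar\theta=\bar A'/\bar A\ge0$ solves $\bar\theta'+\bar\theta^2/k=0$. Put $\psi=(\theta-\bar\theta)_+$. In the first case $\psi$ vanishes near $0$. Where $\psi>0$ we have $\psi'\le F-\psi^2/k-2\bar\theta\psi/k$. So almost everywhere
$$(\psi^{p-1}A)'\le\Big[(p-1)\psi^{p-2}F-\big(\tfrac{p-1}k-1\big)\psi^p-\big(\tfrac{2(p-1)}k-1\big)\bar\theta\psi^{p-1}\Big]A.$$
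Since $p-1>k$, Young's inequality and integration give
$$\int_0^T\psi^pA\le C\big(\mathcal E+\psi(0)^{p-1}A(0)\big).$$
Now integrate $\big((A/\bar A)^{1/p}\big)'\le p^{-1}\psi A^{1/p}\bar A^{-1/p}$ from $r$ to $T$. Apply Hölder's inequality, using $\int_0^T\bar A^{-1/(p-1)}\le CT$. ∎

## 5. Passing to the limit

**Proposition 4.** *Let $B$ be a box. For $j$ in a subsequence, consider congruences of one type with $B\subset\Omega_j$. Let $G_0$ be a weight such that no blow-up of the corresponding causal type is $G_0$-integrable. Then:*

*(a) $\liminf_j\operatorname{osc}_Bu_j>0$.*

*(b) In types I and II there are, along a further subsequence, $(z_j,s_j)\in D_j$ with $\gamma_{z_j}(s_j)\in B$ and $\lim s_j\le k/\beta$, such that $\gamma_{z_j}|_{[0,s_j]}$ converges in $C^1$ to a $G_0$-integrable geodesic of $g$.*

*Proof.* The initial vectors lie in a fixed compact subset of $TM\setminus0$. By (K), all geodesic segments from the source to $B$ lie in a compact set $K$ and have $h$-length at most $L_K$. In particular $\operatorname{osc}_Bu_j$ is bounded in every type.

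By the Vitali–Carathéodory theorem there is a lower semicontinuous weight
$$G\ge1+|\Gamma|+G_*+G_0.$$
Then, everywhere,
$$|\Gamma_j-\Gamma|\le2^{-j}G,\qquad|\Gamma_j|\le2G,\qquad f_j\le4^{-j}G^2.\tag{9}$$
Set $\eta_j=0$ in type III. By (4), $\epsilon_j:=1/j+\int_Z\eta_j^{p-1}dq\to0$.

**Step 1. Choosing one geodesic for each $j$.** Write almost every $y\in B$ as $e(z,s)$. For Borel functions $\varphi\ge0$ on $M$ and $\psi\ge0$ on $Z$,
$$\begin{aligned}\int_B\frac{|V|}{A(z,s)}\Big(\psi(z)+\int_0^s\varphi(\gamma_z(r))A(z,r)\,dr\Big)d\mathrm{vol}_j\\ \le L_K\Big(\int_Z\psi\,dq+\int_K\varphi\,d\mathrm{vol}_j\Big).\end{aligned}\tag{10}$$
To see this, substitute $d\mathrm{vol}_j=A\,dq\,ds$, so that $A(z,s)$ cancels. Enlarge the inner integral to all $r<\ell(z)$ with $\gamma_z(r)\in K$. Then use $\int|V|\,ds\le L_K$ and the injectivity of $e$.

Apply (10) with $\varphi=G^p$ and $\psi=\eta_j^{p-1}/\epsilon_j$, and apply (6). Since $\mathrm{vol}_j(B)$ is bounded below, there is a point $y_j=e(z_j,s_j)\in B$ at which both the integrand of (10) and $|V|/(\operatorname{osc}_Bu_j+1/j)$ are at most a constant $C_0$ independent of $j$.

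Put $v_j=|V(y_j)|$ and $\lambda_j=v_js_j$. Traverse the geodesic backwards and normalize at $y_j$:
$$c_j(\sigma)=\gamma_{z_j}(s_j-\sigma/v_j),\qquad w_j(\sigma)=\frac{A(z_j,s_j-\sigma/v_j)}{A(z_j,s_j)},\qquad0\le\sigma\le\lambda_j.$$
Then $|c_j'(0)|=w_j(0)=1$, and
$$v_j\le C_0(\operatorname{osc}_Bu_j+1/j),\tag{11}$$
$$\int_0^{\lambda_j}G(c_j)^pw_j\,d\sigma\le C_0,\qquad v_j\,w_j(\lambda_j)\,\eta_j(z_j)^{p-1}\le C_0\epsilon_j.\tag{12}$$

**Step 2. Removing the factor $w_j$.** For an integer $\Lambda\ge2$, let $t_j^\Lambda$ be the first $\sigma$ with $|c_j'(\sigma)|=\Lambda$, or $\lambda_j$ if there is none. Put
$$T_*=2^p(k+1)C_0+1,\qquad T=\min(t_j^\Lambda,T_*).$$
Apply (7) to $r\mapsto w_j(T-r)$ with $F=\Lambda^2f_j$. If $w_j(T)=0$, which can happen in type III, use smaller $T$ and take a limit. By (9) and (12), $\mathcal E\le\Lambda^p2^{-jp}C_0$. So for $j\ge j(\Lambda)$ the error term in (7) is at most $\frac12$, and
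$$w_j(\sigma)\ge2^{-p}(1-\sigma/T)^k\qquad(0\le\sigma\le T).$$
Since $G\ge1$, (12) gives $2^{-p}T/(k+1)\le C_0$. Hence $T=t_j^\Lambda<T_*$.

For an interval $I\subset[0,t_j^\Lambda]$, Hölder's inequality and $k<p-1$ now give
$$\int_IG(c_j)\,d\sigma\le C_0^{1/p}\Big(\int_Iw_j^{-1/(p-1)}\Big)^{1-1/p}\le C_1|I|^{1-(k+1)/p}.\tag{13}$$
The constants $T_*$ and $C_1$ do not depend on $\Lambda$.

**Step 3. The limit solves the geodesic equation.** On $[0,t_j^\Lambda]$ we have
$$|\nabla^h_{c_j'}c_j'|\le2\Lambda^2G(c_j),\qquad\big|(1/|c_j'|)'\big|\le2G(c_j).\tag{14}$$
By (13) the curves $c_j'$ in $TM$ are equicontinuous and stay away from the zero section. Along a subsequence $t_j^\Lambda\to t^\Lambda$, and $c_j$ converges in $C^1$ to a curve $c$ on $[0,t^\Lambda]$, including the endpoint velocities. Lower semicontinuity of $G$ and Fatou's lemma show that $c$ also satisfies (13).

For $j\ge m$, (9) gives
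$$|\Gamma_j-\Gamma_m|\le2^{1-m}G,\qquad|\Gamma-\Gamma_m|\le2^{-m}G.$$
For fixed $m$, $\Gamma_m(c_j)\to\Gamma_m(c)$ uniformly. Using (13), let $j\to\infty$ and then $m\to\infty$. We obtain $\Gamma_j(c_j)\to\Gamma(c)$ in $L^1$, in charts. So $c$ is a $G$-integrable geodesic of $g$.

In types II and III it is null. In type I it is timelike, because $g_j(c_j',c_j')=-v_j^{-2}$ and $v_j$ is bounded by (11).

**Step 4. The velocities are bounded.** Suppose $\sup|c_j'|\to\infty$ along a subsequence. A diagonal argument over $\Lambda$ gives a geodesic $c$ in $K$, defined on $[0,t^\infty)$ with $t^\infty=\sup t^\Lambda\le T_*$, such that $|c'(t^\Lambda)|=\Lambda$.

By (13) it is $G$-integrable on the whole interval. By (13) and (14), $1/|c'|$ is uniformly continuous, so it tends to $0$ at $t^\infty$. Thus $c$ is a $G_0$-integrable blow-up, contrary to the hypothesis.

Hence $|c_j'|<\Lambda$ on $[0,\lambda_j]$ for some fixed $\Lambda$, and Steps 2 and 3 apply on this whole interval. Since $|c_j'(\lambda_j)|=|z_j|/v_j$, the numbers $v_j$ are bounded away from zero. With (11) this proves (a). It also gives the convergence claimed in (b).

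**Step 5. Focusing.** In types I and II, apply (8) to $r\mapsto w_j(\lambda_j-r)$. Its initial logarithmic derivative is at most $\eta_j(z_j)/v_j$. By (9) and (12) the error term tends to zero. So $w_j\ge\frac12$ on $[0,\lambda_j]$ for large $j$. Using (9) and (12) again,
$$\eta_j(z_j)\to0,\qquad\int_0^{s_j}f_j|V|^2\,ds\to0\quad\text{along }\gamma_{z_j}.$$
Let $\chi=1-s/s_j$. By (5),
$$(\chi^2\theta)'\le2\chi\chi'\theta-\chi^2\theta^2/k+f_j|V|^2\le k\chi'^2+f_j|V|^2.$$
Integrating over $[0,s_j]$ gives $\beta-\eta_j(z_j)\le k/s_j+o(1)$. Hence $\lim s_j\le k/\beta$. ∎

## 6. Proof of Theorem B

Suppose the timelike blow-ups are negligible. Then Proposition 4 applies, and $G_0$ can be taken larger than any prescribed weight.

Consider a piecewise $C^1$ future timelike curve of length $L$ from $S_0$ to a point $y_0$. Let $0<L'<L$ and choose $y_+\gg y_0$. Choose a compact smooth domain $S'\subset S$ whose interior contains $\{\xi:\Psi(\xi,0)\in J^-(y_+)\}$. Form the type I congruences from $\Sigma_j=\Psi_j(S'\times\{b_j\})$.

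By (O) there is a box $B\ni y_0$ with $\bar B\subset I^-(y_+)$ and $u_j\ge L'$ on $B$ for large $j$.

For large $j$, the set $J_j^+(\partial\Sigma_j)$ misses $B$. Otherwise (K) and the Arzelà–Ascoli theorem give a limit curve from $\Psi(\partial S'\times\{0\})$ to $\bar B$. It is causal for every smooth metric with cones strictly wider than those of $g$, and hence for $g$ [CG]. This contradicts the choice of $S'$.

Thus $B\subset\Omega_j$. In Proposition 4(b) we have $s_j=u_j(\gamma_{z_j}(s_j))\ge L'$. Hence $L'\le(n-1)/\beta$, which proves alternative 2.

We have also shown that a non-negligible family of unit normal geodesics of length at most $(n-1)/\beta$ reaches $\bar B$. By global hyperbolicity, $\bar B$ can be placed outside any compact set. If $S$ is compact, its unit normals form a compact set, so $(M,g)$ is timelike incomplete. Alternative 1 implies incompleteness by §2. ∎

## 7. Proof of Theorem A

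Suppose the null blow-ups are negligible. We must show that the null hypersurfaces issuing from different slices do not merge as $j\to\infty$. The next lemma does this.

**Lemma 5 (uniform push-up).** *Let $x^-\ll x^+$ and $y_j\in J_j^+(x^+)$, with $y_j\to y$. Then some neighbourhood $N$ of $y$ lies in $J_j^+(x^-)$ for infinitely many $j$.*

*Proof.* Take a smooth future timelike curve $\zeta:[-1,1]\to M$ with $\zeta(0)=y$. Take a box $B'$ with closure in $I^+(x^-)\cap I^-(x^+)$. For each $\varepsilon\in(0,1]$, (O) gives
$$B'\subset I_j^+(x^-)\cap I_j^-(\zeta(\varepsilon))\quad\text{for large }j.$$

Suppose that for some $\varepsilon$ the box $B'$ meets $J_j^-(\zeta(-\varepsilon))$ for infinitely many $j$. Then $\zeta(-\varepsilon)\in J_j^+(x^-)$ for infinitely many $j$. Applying (O) to $\zeta(-\varepsilon)\ll y$ proves the lemma.

Otherwise, for each $\varepsilon$ and all large $j$,
$$B'\subset I_j^-(\zeta(\varepsilon))\setminus J_j^-(\zeta(-\varepsilon)).$$
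The time-reversed type III congruences of $\zeta$ then satisfy $B'\subset\Omega_j$ and $\operatorname{osc}_{B'}u_j\to0$. This contradicts Proposition 4(a). ∎

Fix $\delta$ and $K_0$, and form the type II surfaces $\Sigma_j^a$. Choose a compact set $K_1$ whose interior contains $K_0$ and all these surfaces.

We apply Penrose's topological argument [P] to $g_j$. The set $\partial J_j^+(\Sigma_j^\delta)$ is a closed achronal topological hypersurface. It contains the points of $\Sigma_j^\delta$ at which a time function is least. Project it along a timelike vector field to a Cauchy hypersurface of $\hat g$. That hypersurface is also Cauchy for $g$ and $g_j$, so it is connected and noncompact. The projection is continuous and injective, hence open. Therefore $\partial J_j^+(\Sigma_j^\delta)$ has no compact component, and it meets $\partial K_1$ at some point $y_j$.

Choose $\xi_j\in S$ with $y_j\in J_j^+(\Psi_j(\xi_j,\delta,b_j))$. Along a subsequence, $y_j\to y\in\partial K_1$ and $\xi_j\to\xi$. Put $x^\pm=\Psi(\xi,\pm\delta/2,0)$. Then
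$$\Psi(\xi,-\delta,0)\ll x^-\ll x^+\ll\Psi(\xi,\delta,0).$$
By (O), $x^-\in I_j^+(\Sigma_j^{-\delta})$ and $y_j\in J_j^+(x^+)$ for large $j$. Lemma 5 gives an open neighbourhood $N$ of $y$ with $N\subset I_j^+(\Sigma_j^{-\delta})$ along a subsequence.

Choose a box $B$ with $\bar B\subset(N\cap I^-(y))\setminus K_0$. By (O), $B\subset I_j^-(y_j)$ for large $j$. Since $y_j\notin I_j^+(\Sigma_j^\delta)$, the box misses $J_j^+(\Sigma_j^\delta)$. Thus $B\subset\Omega_j$.

Given any weight, take $G_0$ larger than it and apply Proposition 4(b). We obtain a $G_0$-integrable geodesic that starts with a normalized null normal of a slice with $b=0$, $|a|\le\delta$, and reaches $\bar B$ within affine time $(n-2)/\beta$. This is alternative 2.

The normalized normals form a compact set, so either alternative implies null incompleteness. ∎

## 8. Excluding blow-up

*Proof of Proposition C.* A blow-up $\gamma:[0,l)\to M$ has finite $h$-length by (K), so it converges to a point. It therefore suffices to work in one of countably many relatively compact charts of the stated kind.

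Fix a Borel representative of $\partial g$. Choose mollifications $g^{(m)}$ such that
$$G=|\partial g|+\sum_m2^m|\partial g^{(m)}-\partial g|+e^{\kappa\pi/p}\in L^p.$$
Set $G=\infty$ on the null set where the hypothesis fails or where $\Gamma$ is not given by the usual formula in terms of $\partial g$.

Suppose $\gamma$ is $G$-integrable. The chain rule for $g^{(m)}\circ\gamma$ passes to the limit on compact subintervals. The geodesic equation then gives
$$\frac d{ds}g(\gamma',\partial_0)=\tfrac12(\partial_0g)(\gamma',\gamma').$$
The quantities $|g(\gamma',\partial_0)|$, $|\gamma'|$ and $|(x^0)'|$ are comparable. Hence $Y=1/|g(\gamma',\partial_0)|$ tends to $0$ as $s\to l$, and
$$|Y'|\le C\mu(x^0)\,|(x^0)'|\,Y+C\pi(\gamma).$$
The coefficient of $Y$ is integrable because $x^0$ is monotone along $\gamma$. Gronwall's inequality, applied backwards from $l$, and then Jensen's inequality give
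$$Y(s)\le C\int_s^l\pi(\gamma)\le C(l-s)\log\frac C{l-s}.$$
So $\int|\gamma'|\,ds=\infty$, a contradiction. ∎

*Proof of Corollary D.* By Proposition C, alternative 2 of Theorem A holds. Choose a weight equal to $\infty$ outside the Lebesgue points of $\Gamma$. Geodesics integrable for this weight are Filippov solutions.

Take such geodesics $\gamma_i$ for $\delta\to0$ and a compact exhaustion of $M$. On any compact set, $|(\log|\gamma_i'|)'|\le C|\gamma_i'|$ and the $h$-lengths are bounded. So, until $\gamma_i$ first leaves that set, its velocity is bounded above and away from zero, and its acceleration is bounded.

A diagonal subsequence converges in $C^1_{\rm loc}$ to a null curve on an interval $[0,l)$, $l\le(n-2)/\beta$, whose image lies in no compact set. It starts with a normalized normal of $S_0$. Locally uniform limits of Filippov solutions of a first-order system are Filippov solutions [Fi, §7]. So this curve is the required geodesic. ∎
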